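# On the Irreducibility of the Variety of Space Curves

Claude

*Autonomous unpublished manuscript*

The subject of this paper is the Hilbert scheme $H_{d,g,r}$ of smooth connected nondegenerate complex curves of degree $d$ and genus $g$ in $\mathbb P^r$, $r\ge3$. Smooth rational curves form an irreducible variety, whose Schubert degrees and linear genera were computed by Ran [1]. In higher genus there is a prior question: do the curves form one variety, of the expected dimension? Put
$$\rho=g-(r+1)(g-d+r),\qquad \chi=(r+1)d-(r-3)(g-1).$$
Every component has dimension at least $\chi$. For $\rho\ge0$ exactly one component dominates $M_g$, and it has dimension $\chi$ [5], [16]. We prove two results.

- **Theorem A.** *Suppose $\rho\ge0$, and either $r=3$, or $r=4$, or $r=5$ and $d\ge g+4$. Then $H_{d,g,r}$ is irreducible and generically smooth of dimension $\chi$. For $r=3$ it is a normal local complete intersection.*

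- **Theorem B.** *For all $d$ and $g$, the curves in $H_{d,g,3}$ whose normal bundle has $H^1\neq0$ form a locus of dimension at most $\max\{d+2g-1,\ 2d+(3g+7)/2\}$. The same holds for normalizations of singular nondegenerate space curves.*

Severi [2] asserted irreducibility for $d\ge g+r$, and the same assertion for $\rho\ge0$ also goes under his name. Ein [3], [4] proved the first for $r=3,4$. Later work reached $d\ge g$ for $r=3$ and $d\ge g+2$ for $r=4$, with further results for $d=g+1$; see [6], [8], [9]. For $r=5$, Iliev [7] treated $d\ge\max\{11g/10+2,\ g+5\}$. Together with the trigonal examples of Harris and Ein, recalled at the end, Theorem A settles both assertions for every $r$: *irreducibility holds throughout the range $\rho\ge0$ exactly when $r\le4$, and throughout the range $d\ge g+r$ exactly when $r\le5$.*

The method is to regard an obstruction class as a 1-form on the parameter space with values in $H^0(K_C)$. By Clifford's theorem its Cauchy characteristics have small codimension. The curves in each characteristic leaf sweep out a proper subvariety, to which adjunction theory applies.

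## 1. Foliations

We assume $g\ge2$ until the proof of Theorem A. Let $P$ be the universal Picard variety over the stack $M_g$. It is smooth of dimension $4g-3$. For $(C,L)\in P$ write $a=h^0(L)$, $b=h^1(L)$. We use the following standard properties of the map
$$\mu:H^0(L)\otimes H^0(K_C-L)\to T^*_{(C,L)}P$$
dual to the obstruction to extending sections [10, Ch. XXI]. Its image annihilates the tangent space of any smooth subvariety on which $h^0$ is constant. If $\mu$ is injective, the locus $h^0\ge a$ is smooth of codimension $ab$ at $(C,L)$.

If a base point free $V\subset H^0(L)$ defines a map to $\mathbb P^r$, let $N$ denote the normal sheaf modulo torsion. Then $H^1(N)^*$ is the kernel of $\mu$ on $V\otimes H^0(K_C-L)$. It consists of the tensors $\sum\sigma_i\otimes\eta_i$ with $\sum\sigma_i\eta_i=\sum\eta_i\,d\sigma_i=0$. Two independent sections have nonzero Wronskian, so such a tensor, if nonzero, has rank at least 3. Thus $H^1(N)\ne0$ implies $b\ge3$.

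A *family* of degree $d_0$ will mean a smooth projective family $\pi:\mathcal C\to S$ of curves of genus $g$ over an irreducible variety, with a map $f:\mathcal C\to\mathbb P^r$ sending each fibre birationally onto a nondegenerate curve of degree $d_0$. We require the map from $S$ to the Chow variety to be generically finite, and the closure of its image to be $PGL_{r+1}$-invariant. The last condition can always be met by enlarging $S$. We shrink $S$ and pass to generically finite covers freely. The family is *obstructed* if $H^1(N)\neq0$ for its members.

At a general point $s$, the map $T_sS\to H^0(N)$ is injective, since the image curve would be constant along a vector field in the kernel. Hence
$$\dim S\le (r+1)d_0-(r-3)(g-1)+h^1(N).\tag1$$
Also $T_sS$ generates $N$, because it contains the infinitesimal projectivities.

For an algebraic foliation $\mathcal F\subset T_S$, let $G(\mathcal F)\subset N$ be the subsheaf generated on each fibre by $\mathcal F_s$, and let $m(\mathcal F)$ be its rank.

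**Bracket lemma 1.1.** *Let $\lambda:G(\mathcal F)\to\omega_\pi(-D)$ be nonzero, where $D$ consists of $\varepsilon\ge0$ sections imposing independent conditions on the canonical series. Then there is a foliation $\mathcal F_1\subset\mathcal F$ with $m(\mathcal F_1)<m(\mathcal F)$ and*
$$\operatorname{rk}\mathcal F-\operatorname{rk}\mathcal F_1\le\big(m(\mathcal F)-m(\mathcal F_1)\big)(g+1)-1-\varepsilon.\tag2$$

*Proof.* The map $\lambda$ induces $\theta:\mathcal F\to\pi_*\omega_\pi(-D)$, whose kernel $\mathcal F_0$ has corank at most $g-\varepsilon$. On $\mathcal F_0$ the skew form $\Omega(v,w)=\theta([v,w])$ is $\mathcal O_S$-bilinear. Its kernel
$$\mathcal F_1=\{v\in\mathcal F_0:[v,\mathcal F_0]\subset\mathcal F_0\}$$
is a foliation, by the Jacobi identity.

Fix a general $s$ and put $C=C_s$, $U=\mathcal F_{0,s}$. Let $E$ be the image of the map $U\otimes\mathcal O_C\to U^*\otimes K_C$ given by $\Omega$, and let $2j$ be its rank. Then $E$ is globally generated, $U/\mathcal F_{1,s}\subset H^0(E)$, and $\Omega$ induces an injection $E\to E^*\otimes K_C$. Therefore $\deg E\le 2j(g-1)$, and all Harder–Narasimhan slopes of $E$ lie in $[0,2g-2]$. Clifford's theorem for semistable bundles with such slopes says $h^0\le\frac12\deg+\operatorname{rk}$ [11, Thm. 2.1]. It gives $h^0(E)\le j(g+1)$, so
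$$\operatorname{rk}\mathcal F-\operatorname{rk}\mathcal F_1\le (j+1)(g+1)-1-\varepsilon .$$
It remains to show $m(\mathcal F_1)\le m-j-1$, where $m=m(\mathcal F)$.

Let $\Lambda$ be the local analytic leaf of $\mathcal F$ through $s$. Near a general point of $C$, the map $f|_{\mathcal C_\Lambda}$ is a submersion onto a manifold of dimension $m+1$. Choose coordinates $z,y_1,\dots,y_m$ there in which the curves are graphs $y=y(z,s)$. Write $\lambda(\partial/\partial y_i)=p_i(z,s)\,dz$, so $p\ne0$. For fixed $z$, the value of $\theta$ is the 1-form $\alpha=\sum p_i\,dy_i$ on $\Lambda$. Since $\alpha$ vanishes on $\mathcal F_0$, the value of $\Omega$ is the restriction of $-d\alpha=\sum dy_i\wedge dp_i$.

Consider the map $(dy,dp)$ from $U$ to the standard symplectic space $\mathbb C^{2m}$. Its image is orthogonal to the vector $(0,p)$ and contains a symplectic subspace of dimension $2j$. The image of $\mathcal F_{1,s}$, together with $(0,p)$, spans an isotropic space orthogonal to that subspace. This span thus has dimension at most $m-j$. Projection to the $y$-coordinates kills $(0,p)$, so $m(\mathcal F_1)=\dim dy(\mathcal F_{1,s})\le m-j-1$. ∎

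Below, "very general" means outside any prescribed countable union of proper subvarieties.

**Sweeping theorem 1.2.** *Let $S$ be a family with $h^1(N)>(r-1)\varepsilon$, where $0\le\varepsilon\le g$. There is an integer $m$, $0\le m\le r-2$, such that the following holds with*
$$t=(r-1-m)(g+1)-1-\varepsilon .$$
*If $m=0$, then $\dim S\le t$. If $m>0$, there is an irreducible variety $Y\subset\mathbb P^r$ of dimension $m+1$ such that, for any resolution $X\to Y$, some very general member $C$ of $S$ lifts to $X$, moves in a covering family there, and satisfies $H^1(N_{C/X})=0$ and*
$$\dim S\le t+x+(2-m)(g-1),\qquad x:=-K_X\cdot C.\tag3$$

*Proof.* As $N$ has rank $r-1$, there is a nonzero map $N\to K_C$ vanishing at $\varepsilon$ general points. Apply Lemma 1.1 to $T_S$, and then repeatedly with $\varepsilon=0$ as long as $H^1(G(\mathcal F))\ne0$ on the general fibre. We end with a foliation $\mathcal F$ of corank at most $t$, for which $G=G(\mathcal F)$ has rank $m\le r-2$ and $H^1(G)=0$. If $m=0$ then $\mathcal F=0$.

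Otherwise let $\Lambda$ be the local leaf through a very general point $s$, and let $Y$ be the Zariski closure of $f(\mathcal C_\Lambda)$. Clearly $\dim Y\ge m+1$. We get equality by the jet count of Hartshorne and Bogomolov–McQuillan [12]. Filter the forms of degree $n$ on $Y$ by their order of vanishing along $C_s\subset\mathcal C_\Lambda$. By the local description of $f|_{\mathcal C_\Lambda}$ above, the leading term of order $i$ lies in the subbundle
$$\operatorname{Sym}^iG^*\otimes L^n\subset\operatorname{Sym}^i\mathcal F_s^*\otimes L^n .$$
Since $H^1(G)=0$, all quotients of $G$ have slope at least $g-1\ge1$. So this subbundle has maximal slope at most $nd_0-i$. It has no sections for $i>nd_0$, and at most $nd_0+1$ times its rank otherwise. The Hilbert function of $Y$ is therefore $O(n^{m+1})$.

The meromorphic map $\mathcal C_\Lambda\dashrightarrow X$ is holomorphic outside codimension 2. After moving $s$ in $\Lambda$, keeping it very general, we may assume that this map is holomorphic along $C=C_s$ and that $C$ is not contained in the exceptional locus. Then $G$ is a subsheaf of full rank in $N_{C/X}$ modulo torsion. Hence $H^1(N_{C/X})=0$, and
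$$\operatorname{rk}\mathcal F\le h^0(N_{C/X})=x+(2-m)(g-1).\qquad∎$$

## 2. Scrolls

The data $C\to X\to\mathbb P^r$ fall into countably many algebraic families. Since $C$ is very general, the one containing our data dominates $S$, and we may count parameters. If the maps $X\to\mathbb P^r$ in question depend on $p$ parameters, then $H^1(N_{C/X})=0$ gives
$$\dim S\le p+x+(2-m)(g-1).\tag4$$

Let $H$ be the hyperplane class. Call $X$ a *scroll* if it is a $\mathbb P^m$-bundle over a curve $\Gamma$ whose fibres are embedded linearly. Let $\gamma$ be the genus of $\Gamma$, let $e=H^{m+1}$, and let $k\ge1$ be the degree of $C\to\Gamma$. Put $u=e+2\gamma-2\ge 2\gamma$.

The scroll is given by a map from $\Gamma$ to a Grassmannian. The pulled back tangent bundle is globally generated, so it has $h^0\le\deg+\operatorname{rk}$. Thus
$$\begin{gathered}x=(m+1)d_0-ku,\\ p\le(r+1)e+3\gamma-3+(m+1)(r-m)\le(r+1)u+2r-1+(m+1)(r-m).\end{gathered}\tag5$$
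If $k=1$, then $\gamma=g$ and $x\le(m+1)d_0-2g$.

When $m=1$ we take for $X$ the minimal resolution of the normalization of $Y$. Then $K+H$ is nonnegative on $(-1)$-curves, so the cone theorem leaves three possibilities: $K+H$ is nef; $X$ is a scroll; or $(X,H)=(\mathbb P^2,\mathcal O(2))$, the *Veronese case*, where $x=3d_0/2$.

**Proof of Theorem B.** Apply Theorem 1.2 with $r=3$, $\varepsilon=0$ to an obstructed family of degree $d$. If $m=0$, then $\dim S\le2g+1$. Let $m=1$, so $t=g$.

- If $K+H$ is nef, then $x\le d$, and (3) gives $\dim S\le d+2g-1$.
- For a scroll with $k=1$, (3) gives $\dim S\le 2d-1$.
- For a scroll with $k\ge2$ we have $x\le2d-2u$ and $p\le4u+9$. The average of (3) and (4) gives $\dim S\le2d+(3g+7)/2$.
- In the Veronese case $p=15$ and $d\ge8$. The same average gives $\dim S\le(3d+3g+13)/2\le 2d+(3g+7)/2$. ∎

From now on $(d,g,r)$ satisfies the hypotheses of Theorem A. Explicitly, $4d\ge3g+12$ if $r=3$, and $5d=4g+20+\rho$ if $r=4$. Call an obstructed family $S$ of degree $d_0=d-\beta$ *large* if
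$$\dim S+\beta\ge\chi-1 .$$
Here $0\le\beta\le g$, and we require $\beta=0$ if $r=5$.

**Reduction lemma 2.1.** *For $r=3$ there are no large families. For $r=4,5$, let $S$ be a large family whose general member is not a double cover. Then Theorem 1.2 holds with $m=1$, and*
$$x\ge5d-4g-1\ge19\quad(r=4),\qquad x\ge6d-6g\ge24\quad(r=5).$$

*Proof.* For $r=3$, Theorem B gives $\dim S+\beta\le4d-2$.

Let $r\ge4$. By (1), $h^1(N)\ge r\beta-1$, so Theorem 1.2 applies with $\varepsilon=\max(\beta-1,0)$. For $m=1$ the stated bounds follow from (3). We exclude the other values of $m$.

For $m=2$ we use the following consequence of adjunction theory [13, Prop. 1.3]. If $K+2H$ is not pseudoeffective on a resolution of a nonlinear threefold $Y$, then $Y$ has a resolution which is a scroll, a smooth quadric in $\mathbb P^4$, or the blown-up Veronese cone $\mathbb P_{\mathbb P^2}(\mathcal O\oplus\mathcal O(2))$ with its tautological class $H$. If $K+2H$ is pseudoeffective, then $x\le2d_0$. On the blown-up cone, $-K=2H+\ell$ and $H-2\ell$ is effective, where $\ell$ is pulled back from a line. So there $x\le5d_0/2$.

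**Case 1: $r=4$.** Here $\dim S+\beta\ge5d-g\ge3g+20$. If $m=0$, then $\dim S+\beta\le3g+3$.

Let $m=2$, so $t\le g$. If $x\le5d_0/2$, then $\dim S\le g+5d_0/2$. For a scroll with $k=1$, $\dim S\le3d_0-g$. For the quadric, $x=3d_0$ and $p=14$; for a scroll with $k\ge2$, $x\le3d_0-2u$ and $p\le5u+13$. In these last two cases, averaging (3) and (4) with weights $\frac35,\frac25$ gives $\dim S\le3d_0+(3g+28)/5$. Each bound implies $\dim S+\beta<5d-g$.

**Case 2: $r=5$.** Here $\dim S\ge6d-2g+1\ge4d+9$. If $m=0$, then $\dim S\le4g+3$.

If $m=3$, Kawamata–Viehweg vanishing shows that $H^0(K_X+4H)$ surjects onto $H^0(K_D+H)\ne0$, where $D$ is a general curve section. Hence $x\le4d$ and $\dim S\le4d+1$.

Let $m=2$, so $t=2g+1$. If $x\le2d$, then $\dim S\le2d+2g+1$. For a scroll with $k=1$, $\dim S\le3d+1$, and $k=2$ is excluded by hypothesis. For $k\ge3$ we have $p\le6u+18$, and the average of (3) and (4) gives $\dim S\le3d+g+19/2$. For the Veronese cone, $h^0(H)=7$ and the automorphism group has dimension 15, so $p\le26$ and $\dim S\le5d/2+26$. Here $d\ge12$ by Clifford's theorem, since $b\ge3$ forces $a\ge8$. All these bounds are less than $4d+9$. ∎

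## 3. Surfaces

In this section $r\in\{4,5\}$, $g\ge7$, and $S$ is a large family whose general member is not a double or triple cover of any curve. Lemma 2.1 places $C$ on a surface $X$ with $x\ge19$. We write $C$ also for its image on any model of $X$; this is a nef divisor. As $K\cdot C<0$, the surface is birationally ruled. Let $\gamma$ be its irregularity.

No fibration of $X$ has a fibre $F$ with $C\cdot F=1$. Indeed, $(H+d_0F)^2\ge2d_0$ and $C\cdot(H+d_0F)=2d_0$, so the Hodge index theorem would give
$$2g-2+x=C^2\le2d_0\le2d,$$
contrary to the bounds on $x$ in Lemma 2.1.

Contract $(-1)$-curves disjoint from $C$ as long as possible, obtaining $X_0$. Then contract $(-1)$-curves $E$ with $C\cdot E=1$ as long as possible, obtaining $X_1$. The second process creates no $(-1)$-curves disjoint from $C$, since the points it blows down to lie on $C$.

**Nef lemma 3.1.** *The divisor $2K+C$ is nef on $X_1$. For each of $X$, $X_0$, $X_1$, the triples consisting of the surface, the map from $C$, and a line bundle on the surface depend on at most*
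$$g+9-9\gamma-2K^2-K\cdot C\tag6$$
*parameters.*

*Proof.* If $2K+C$ is not nef, it is negative on a $K$-negative extremal ray. This ray is not spanned by a $(-1)$-curve. So either $X_1$ is a $\mathbb P^1$-bundle and $C$ has fibre degree at most 3, or $X_1=\mathbb P^2$ and $C$ has degree at most 5. Both have been excluded.

It follows that a general ruling or line meets $C$ in at least 4 points. The tangent bundle along such a rational curve has summands of degree at most 2, so no nonzero vector field vanishes on $C$. The pairs (surface, map from $C$) therefore depend on at most $h^0(N_{C/X})+h^1(T)-h^0(T)$ parameters. Now $h^2(T)=0$, $\chi(T)=2K^2-10(1-\gamma)$, and the normal sheaf is nonspecial on each model. The line bundle adds $\gamma$ parameters. ∎

**Hodge lemma 3.2.** *Suppose $K+H$ is nef on $X$. Push $H$ forward to $X_0$, and there put $n=-K^2$, $h=H^2$, $y=-K\cdot H$. Then $x\le d_0$, and*
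$$3n+4x\le C^2+9,\tag7$$
$$(\xi-1)(n+\xi h)\,C^2\le(\xi d_0-x)^2\quad\text{for all }\xi\ge1,\tag8$$
$$2y\le d_0,\qquad 2n+x+2y\le d_0,\tag9$$
$$h^0(X_0,H)\le\max\{2+h/2,\ 1+(h+y)/2\}.\tag{10}$$

*Proof.* Passing to $X_0$ changes neither $H|_C$ nor $x$, and $H$ and $K+H$ stay nef. Thus $x\le d_0$.

If $X_0\to X_1$ consists of $\delta$ blow-ups, then $2K+C$ is the pullback of a nef divisor plus the $\delta$ total exceptional divisors. Hence $(2K+C)^2\ge-\delta\ge-9-n$, which is (7). Intersecting $2K+C$ with $H$ and with $K+H$ gives (9). The identity
$$(K+\xi H)^2=(\xi-1)(n+\xi h)+\xi(K+H)^2$$
and the Hodge index theorem give (8).

Finally, $|H|$ has no fixed component, and resolving its base points can only decrease $h$ and $y$. Restrict to a general member of the resolved system. Clifford's theorem or Riemann–Roch then gives (10). ∎

## 4. Projections

**Projection theorem 4.1.** *The general curve of any component of $H_{d,g,r}$ is nonspecial or linearly normal.*

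Suppose instead that the general curve of a component $Z$ has $a>r+1$ and $b>0$. Let its image $Z'\subset P$ have codimension $c$. Let $\nu$ and $\tau$ be the dimensions of the image and of the general fibre of $Z'\to M_g$. Then
$$\chi\le\dim Z=\nu+\tau+(r+1)a-1=\chi+(r+1)b-c.\tag{11}$$

Fix a general $(C,L)\in Z'$. On the Grassmannian of $(r+1)$-dimensional subspaces $V\subset H^0(L)$, the map $\mu$ sends $b$ copies of the tautological subbundle to a trivial bundle of rank $c\le(r+1)b$. It fails to be injective on a locus of codimension at most 1: if the ranks are equal, its determinant is a section of an ample line bundle.

The $V$ which do not give an embedding have codimension at least $r-2$, since their centres of projection meet the secant variety. Those which do not give a base point free birational series have codimension at least $r-1$, since their centres meet the cone over $C$ with vertex a fixed point of $C$.

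We thus obtain a large family $S$ with $\beta=0$ which dominates $Z'$ and, for $r\ge4$, consists of smooth curves. For $r=3$ this contradicts Lemma 2.1. Assume $r\ge4$. Then $a\ge6$ and $b\ge3$, so $g\ge8$ by Clifford's theorem.

To bound $\nu$ from below we use, as in [5] and [8], the inequality of Castelnuovo and Accola–Griffiths–Harris for special birationally very ample series [5, p. 73]:
$$\tau+3a\le h^0(2L)+3 .$$
If $2L$ is nonspecial, it gives $\tau+(r+1)a\le\frac{r+1}{3}(2d-g+4)$. By (11), $\nu\ge(5d+2g-14)/3$ for $r=4$ and $\nu\ge2d-5$ for $r=5$. In both cases
$$\nu\ge2g+2.\tag{12}$$

If $2L$ is special, then $d\le g-1$, so $r=4$ and $g\ge25$. We have $h^0(2L)\le d+1$, and $3L$ is nonspecial. Castelnuovo's estimate
$$h^0(3L)-h^0(2L)\ge\min(d,3a-5)=3a-5$$
[10, Ch. III] then yields
$$\tau+3a\le d+4,\qquad\tau+6a\le3d-g+9.\tag{13}$$

**Covering lemma 4.2.** *The general curve of $Z$ is not a double or triple cover.*

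*Proof.* Suppose it is a cover of degree $k\in\{2,3\}$ of a curve $\Gamma$ of genus $\gamma$. Counting branch points,
$$\nu\le2g-2-(2k-3)(\gamma-1)\le2g+1.\tag{14}$$
So (12) fails and (13) holds.

**Case 1: a general fibre imposes independent conditions on $|L|$.** Choose $k$ sections $\sigma_i$ independent on it. The map $\eta\mapsto(\operatorname{Tr}\sigma_i\eta)_i$ embeds $H^0(K_C-L)$ in $H^0(K_\Gamma)^k$. So $b\le k\gamma$, and (14) gives $\nu\le2g+1-b/2$. Using $b=a+g-1-d$ and the average of the inequalities (13),
$$\dim Z\le\tfrac12(3g+d+1)+\tau+\tfrac92a\le g+\tfrac52d+7<\chi .$$

**Case 2: $k=3$ and the fibres are collinear.** By (13), $\tau+5a\le(7d-2g+22)/3$. Hence $\nu\ge(8d-g-16)/3>9g/5+1$, and (14) gives $3\gamma<g/5$.

The trisecant lines form a scroll over $\Gamma$ in which $C$ is embedded. Adjunction gives $3e=2d-g-2+3\gamma$, so $x=g+8-9\gamma>0$. Thus the normal bundle of $C$ in the scroll is nonspecial, and (4), (5) apply to $Z$:
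$$\dim Z\le x+g+5e+3\gamma+2=\tfrac13(10d+g+20)-\gamma<\chi .$$
Both cases contradict (11). ∎

We can now apply §3 to $S$. The curve $C$ is smooth on $X$, $X_0$ and $X_1$.

Suppose first that $2L$ is nonspecial. On $X_1$ put $x_1=-K\cdot C\ge x\ge19$. Then
$$0\le(2K+C)^2=4K^2-3x_1+2g-2 .$$
By (6), $\nu\le2g+8-x_1/2$, contradicting (12).

Suppose next that $2L$ is special. Then $r=4$, $g\ge25$, $d=\frac45g+4+\frac15\rho<g$, and
$$\dim S\ge\chi-1=3g+20+\rho.\tag{15}$$
On $X$ and on $X_0$ we have $C^2=2g-2+x\ge2g+10$, so
$$H^2\le\frac{d^2}{2g+10}\le\tfrac8{25}(g+5)+\tfrac15\rho.\tag{16}$$
We contradict (15) for each type of surface.

In the Veronese case $p=21$, and (4) gives $\dim S\le\frac{11}5g+26+\frac3{10}\rho$.

For a scroll we have $k\ge4$, and (4), (5), (16) give
$$\dim S\le2d+g+10+e\le\tfrac{73}{25}g+\tfrac{98}5+\tfrac35\rho .$$

Finally let $K+H$ be nef. Applying (6) on $X_0$,
$$\dim S\le g+8+2n+x+5h^0(X_0,H).$$
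If $h^0(X_0,H)\le1+(h+y)/2$, then (9) and (16) give
$$\dim S\le g+13+\tfrac54d+\tfrac52h\le\tfrac{14}5g+22+\tfrac34\rho .$$
Otherwise $h^0(X_0,H)\le2+h/2$, by (10). By (7), $n\le(2g+7)/3-x$. By (8) with $\xi=3$,
$$2n+6h\le\frac{9(d-4)^2}{2g}\le\tfrac{72}{25}g+\tfrac95\rho .$$
Therefore
$$\dim S\le g+18+x+\tfrac76n+\tfrac5{12}(2n+6h)\le\tfrac{134}{45}g+18+\tfrac34\rho .$$
All four bounds are less than $3g+20+\rho$. This proves Theorem 4.1. ∎

## 5. Connectedness

It remains to treat the linearly normal special curves. Let $W\subset P$ be the determinantal scheme of line bundles of degree $d$ with $h^0\ge r+1$. For $d<g+r$, each of its components has dimension at least
$$w=3g-3+\rho=\chi-(r+1)^2+1 .$$

**Connectedness theorem 5.1.** *Let $r\in\{3,4\}$, $\rho\ge0$ and $g-d+r\ge2$. Then $W$ is normal and irreducible of dimension $w$. At its general point $a=r+1$ and $\mu$ is injective.*

*Proof.* Note that $g\ge2r+2$. Let $\Sigma\subset W$ be the closed set where $a>r+1$ or $\mu$ is not injective. We claim that $\dim\Sigma\le w-2$.

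Suppose $Z\subset\Sigma$ is irreducible of dimension at least $w-1$. Write its general member as $L=L_0+D$, where $D$ is the base divisor, of degree $\beta\le g$.

**Case 1: $|L_0|$ is not birational.** Then $L_0$ is pulled back under a cover of degree $k\ge2$ from a curve of genus $\gamma$, and $\beta\le d-kr$. Counting the cover, the line bundle and $D$,
$$\dim Z\le2g-2-(2k-3)(\gamma-1)+\gamma+d-kr\le2g+d-2r-1 .$$
This is at most $w-2$, because $3d\ge2g+10$ when $r=3$ and $4d\ge3g+16$ when $r=4$.

**Case 2: $|L_0|$ is birational.** General $(r+1)$-tuples of sections of $L_0$ form a family $S$ of degree $d_0=d-\beta$ with
$$\dim S+\beta\ge\chi-1+(r+1)(a-r-1).$$
It is obstructed: by (1) if $\beta>0$ or $a>r+1$, and by the definition of $\Sigma$ otherwise. So $S$ is large. By Lemma 2.1, $r=4$; thus $g\ge10$ and $w-2=5d-g-25$.

If $C$ is a double or triple cover, then (14) and Martens' bound $\dim W^4_d(C)\le d-8$ [10, Ch. IV] give $\dim Z\le2g+d-7\le w-2$.

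Otherwise §3 applies, and $\dim Z-\beta$ is bounded by (6) on $X$ or on $X_0$. In the Veronese case this bound is $3d_0/2+g-9$. For a scroll we have $k\ge4$, $e\ge3$ and $K^2=8-8\gamma$, so it is at most $2d_0+g-11$. In both cases $\dim Z\le2d+g-11\le w-2$.

Now let $K+H$ be nef. Taking $\xi=2-x/d_0$ in (8), or letting $\xi\to1$ if $x=d_0$, gives
$$nC^2\le4d_0(d_0-x).$$
If $n>\frac54(d_0-x)$, then (7) and $d_0\ge x\ge19$ give $C^2>\frac{16}5d_0$, contradicting this inequality. Hence $n\le\frac54(d_0-x)$, and
$$\dim Z\le g+9+2n+x+\beta\le g+9+\tfrac52d-\tfrac32x<w-2 .$$
The claim is proved.

So $W$ is smooth of dimension $w$ outside a subset of codimension at least 2. Being determinantal of the expected dimension, it is Cohen–Macaulay, and hence normal. We must show that it is connected.

For $\rho>0$ every fibre of the proper map $W\to M_g$ is nonempty and connected, by Fulton–Lazarsfeld [14]. So $W$ is connected.

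For $\rho=0$ only one component dominates $M_g$, by Eisenbud–Harris [16]. It suffices to show that every connected component $W'$ dominates. Let $C$ lie in its image. Étale locally near $C$, the scheme $W$ is the degeneracy locus of a map of bundles $E\to F$, with $\operatorname{Hom}(E,F)$ ample on $\operatorname{Pic}^d(C)$ [14]. Intersecting the corresponding section of $\operatorname{Hom}(E,F)$ with the determinantal cone gives a zero-cycle class on each fibre. The section has ample normal bundle, so the part supported on $W'_C$ has positive degree [15, §§12.1–12.2]. As $W'$ is proper over $M_g$, this degree is locally constant [15, §10.2]. Hence $W'$ meets all nearby fibres. ∎

**Proof of Theorem A.** If $d\ge g+r$, Theorem 4.1 shows that the general curve of every component is nonspecial; for $g\le1$ this is automatic. Nonspecial curves form an irreducible family and have $H^1(N)=0$.

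If $d<g+r$, the general curve of every component is linearly normal, so is determined up to projectivity by a point of an open subset of $W$. For $g-d+r=1$, $W$ consists of the residuals of effective divisors, so is irreducible, and $H^1(N)=0$ because $b=1$. For $g-d+r\ge2$ we have $r\le4$, and Theorem 5.1 applies. This proves irreducibility and generic smoothness.

For $r=3$, the Hilbert scheme is locally defined by $h^1(N)$ equations in a smooth space of dimension $h^0(N)$. It has dimension $4d=\chi$, so it is a local complete intersection. By Theorem B it is smooth in codimension 1, hence normal. ∎

**Sharpness.** The following construction is that of Harris [5] and Ein [4]. Let $A$ be the pencil on a general trigonal curve, and let $L=K_C-iA$ with $0\le 2i\le g-5$. Then $L$ is very ample, $d=2g-2-3i$, $a=g-2i$ and $b=i+1$. If $a\ge r+1$, the embeddings in $\mathbb P^r$ by sections of such bundles form a family of dimension
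$$\chi+(r+1)(i+1)-(2g-4).$$
Take $r\ge5$ and $g$ large with $(r+1)(i+1)=2g-4$. Then $\rho\ge0$, and this family has dimension $\chi$ but does not dominate $M_g$. So $H_{d,g,r}$ is reducible. For $r=5$ the degree is $g+3$, and for $r\ge6$ it exceeds $g+r$.
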